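# Long-range correlations and Gaussian fluctuations in the steady state of open non-gradient exclusion processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study symmetric exclusion processes on a chain between two reservoirs, with a hopping rate that is an arbitrary positive, reflection symmetric function of the neighbouring sites. A constant rate gives the open SSEP, whose steady state is known in closed form. For a general rate neither integrability, duality nor the gradient condition is available. We prove that, for all reservoir densities, the density fluctuations in the steady state converge with all exponential moments to the Gaussian field predicted by fluctuating hydrodynamics. Long-range correlations are present whenever the two reservoir densities differ. The main step is a low-energy estimate for the associated spin chain in a rotated magnon basis. It shows that the current of every such process is a lattice gradient plus a time derivative, up to a rapidly decaying remainder.

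## 1 Introduction

Since Spohn's work [1] it has been expected that a diffusive lattice gas carrying a current between two reservoirs is correlated across the whole system. Fluctuating hydrodynamics expresses these correlations through two transport coefficients, see [2] for an overview. The evidence comes mainly from exact solutions. For the open Symmetric Simple Exclusion Process (SSEP) one knows the large deviations of the density [3] and a central limit theorem [4]. Frassek [5] obtained all its correlation functions in closed form from a change of basis that makes the spin chain triangular, and asked about the macroscopic limit. Related structures exist for non-compact chains [6, 7].

The macroscopic limit of such formulas matters because it should not depend on solvability. In this article we prove this for the Gaussian fluctuations. We consider occupation numbers $\eta_x\in\{0,1\}$ and the bulk generator
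$$
L=\sum_x c_x\nabla_x,\qquad \nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta),\qquad c_x=\tau_xc. \tag{1.1}
$$
Here $\eta^{x,z}$ is $\eta$ with the sites $x,z$ exchanged, and $\tau_x=\tau^x$ moves a function $x$ sites to the right. The rate $c$ is any strictly positive function of the $\eta_z$ with $-R<z\le R$, $z\ne0,1$, which is invariant under $z\mapsto1-z$.

On the chain $\{1,\dots,N\}$ we keep the bonds $1\le x<N$ and set $\eta_z=0$ outside. Particles are inserted at the left (right) end at rate $\alpha$ ($\delta$) and removed at rate $\gamma$ ($\beta$), all four rates being positive. The reservoir densities are $\rho_a=\alpha/(\alpha+\gamma)$ and $\rho_b=\delta/(\beta+\delta)$, and $\mu$ is the steady state.

The current is $j=c(\eta_0-\eta_1)$. The process is called gradient if $j=h-\tau h$ for a local function $h$. This is exceptional and already fails for $c=1+\eta_{-1}\eta_2$. In general the mobility $\sigma$ and diffusivity $D$ are given by the variational formula [8–10]
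$$
\sigma(\rho)=\chi(\rho)D(\rho)=\inf_{F\text{ local}}\tfrac12\,\mathbb E_\rho\Big[c\Big(\eta_0-\eta_1+\nabla_0\sum_x\tau_xF\Big)^2\Big], \tag{1.2}
$$
where $\chi=\rho(1-\rho)$ and $\mathbb E_\rho$ refers to the Bernoulli measure. Put $\Phi(\rho)=\int_0^\rho D$. The profile $\bar\rho$ on $[0,1]$ is defined by
$$
\Phi(\bar\rho(y))=(1-y)\Phi(\rho_a)+y\,\Phi(\rho_b).
$$
Let $\bar\sigma(y)=\sigma(\bar\rho(y))$, let $\mathcal A=D(\bar\rho(y))\partial_y^2$ with Dirichlet boundary conditions, and let $p_s$ be the kernel of $e^{s\mathcal A}$. The fluctuation field and the predicted correlation function are
$$
Y_N(G)=\frac1{\sqrt N}\sum_{x=1}^NG\big(\tfrac xN\big)\big(\eta_x-\bar\rho(\tfrac xN)\big),\qquad
\mathcal C(y,y')=\int_0^\infty\! ds\int_0^1\!dw\;\bar\sigma''(w)\,p_s(w,y)\,p_s(w,y').
$$

**Theorem 1.** *For every rate $c$ as above, all $\alpha,\beta,\gamma,\delta>0$ and every real $G\in C_c^\infty(0,1)$,*
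$$
\lim_{N\to\infty}\log\mathbb E_\mu e^{Y_N(G)}=\frac12\int\chi(\bar\rho)\,G^2+\frac12\iint\mathcal C(y,y')G(y)G(y'). \tag{1.3}
$$
*Thus the finite-dimensional distributions of $Y_N$ converge, with all moments, to those of a centred Gaussian field. The kernel $\mathcal C$ is bounded, and it is non-zero whenever $\rho_a\neq\rho_b$.*

In particular, when tested against smooth functions with disjoint supports, $N\operatorname{Cov}_\mu(\eta_x,\eta_z)$ converges to $\mathcal C$. For $c=1$ one gets $\mathcal C=-(\rho_a-\rho_b)^2y(1-y')$ for $y<y'$, in agreement with [1, 5]. The three levels of generality are compared in Table 1.

| | open SSEP | gradient rates | general rates |
|---|---|---|---|
| current $j$ | $\eta_0-\eta_1$ | $h-\tau h$ | $h-\tau h-LF+V$, $V$ small |
| diffusivity | $1$ | $\partial_\rho\mathbb E_\rho h$ | (1.2) |
| steady state fluctuations | [1, 4, 5] | Theorem 1 | Theorem 1 |

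*Table 1: The classes of processes considered in this article.*

The law of large numbers for the profile was proved in [11] for gradient models and in [12] for a non-gradient model. For non-gradient rates the fluctuations are known in equilibrium [13]. Out of equilibrium, finite-time fluctuations of models of gradient type were treated in [14, 15], and the steady state of a reaction-diffusion model in a perturbative regime in [16]. We know of no earlier central limit theorem for the non-equilibrium steady state of a non-gradient process (1.1).

The obstacle is the remainder $V$ in Table 1. The method of Varadhan and Quastel [8, 9] shows that it can be made small, and Funaki, Gu and Wang [17] obtained a power law with a small exponent in every dimension. Fluctuations, however, require Fick's law with an error $o(N^{-1/2})$.

We reach this precision by working in a rotated magnon basis, as in [5]. The generator is no longer triangular there, but it is banded. We apply the compactness method of Avellaneda and Lin [18], with the diameter of a magnon configuration as the radial variable. Reflection symmetry excludes all slow modes below a cubic harmonic polynomial of three magnons, and this gives a large exponent. An entropy production estimate then shows that $V$ affects the steady state only to second order.

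Section 2 contains the low-energy estimate for the spin chain. In Section 3 we turn it into a decomposition of the current that holds simultaneously at all densities. Theorem 1 is proved in Section 4, and Section 5 lists some open questions. The appendices contain the classification of closed forms and the standard inequalities that we use. Throughout, $C$ and $\kappa$ denote large and small positive constants.

## 2 The non-gradient spin chain

In this section we work on $\mathbb Z$. We introduce the magnon basis in Section 2.1, derive the low-energy estimate from a one-step inequality in Section 2.2, and prove that inequality in Section 2.3.

### 2.1 Magnon basis

For $0<\rho<1$ the functions $\psi_A=\prod_{x\in A}(\eta_x-\rho)/\sqrt\chi$, with $A\subset\mathbb Z$ finite, are an orthonormal basis for the Bernoulli measure. We call $|A|$ the magnon number and identify a function with its coefficients. Then $\nabla_x$ and $\tau_x$ act by exchanging and shifting the points of $A$, independently of $\rho$. Multiplication by $\eta_z$ acts at site $z$ as the projection
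$$
\begin{pmatrix}\rho&\sqrt\chi\\ \sqrt\chi&1-\rho\end{pmatrix}. \tag{2.1}
$$
Hence $c$ is a symmetric operator with spectrum in $[\min c,\max c]$. It changes $A$ only near the origin, not at $0$ or $1$, and extends continuously to $\rho\in[0,1]$.

Let $\mathcal H$ be the $\ell^2$ space over non-empty finite sets modulo translations. A vector is called finite if it has finite support. For a local function $f$ let $[f]\in\mathcal H$ be the finite vector of coefficients of $\sum_x\tau_xf$. A function $u$ on translation classes is also a function on sets, and we put $du=\nabla_0u$. The Hamiltonian is defined by $H[f]=-[Lf]$, or equivalently
$$
\langle u,Hv\rangle=\tfrac12\langle du,c\,dv\rangle\qquad(v\text{ finite}). \tag{2.2}
$$
It is a symmetric matrix with finitely many entries in each row. We also write $H$ for its Friedrichs extension.

Let $e=\psi_{\{0\}}-\psi_{\{1\}}$ and let $\mathcal R$ be the closure of $\{dv:v\text{ finite}\}$. Elements of $\mathcal R$ have no one-magnon component, so $e\perp\mathcal R$. By (1.2), $2D$ is the minimum of $\langle w,cw\rangle$ over $w\in e+\mathcal R$. The minimiser $e_\rho$ is characterised by $ce_\rho\perp\mathcal R$. Therefore
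$$
\langle e_\rho,(c-D)e\rangle=0,\qquad \min c\le D\le\max c. \tag{2.3}
$$
Set $\rho=\sin^2\phi$. Then $c$, and hence $D$, is analytic in $\phi\in\mathbb R$. Conjugation by $(-1)^{|A|}$ changes the sign of $\sqrt\chi$ in (2.1) and preserves the minimum. So $D$ is even in $\phi$ about the points where $\rho=0,1$, and is thus analytic in $\rho\in[0,1]$; cf. [19] for smoothness.

We need two inequalities. For any symmetric matrix and any diagonal matrix $\zeta$ of finite support,
$$
\langle\zeta u,H\zeta u\rangle=\langle\zeta^2u,Hu\rangle-\tfrac12\sum_{A,A'}H_{AA'}(\zeta_A-\zeta_{A'})^2u_Au_{A'}. \tag{2.4}
$$
The term $c_x\nabla_x$ acts only on sets that meet $\{x,x+1\}$. Hence only boundedly many of these terms can move the leftmost or rightmost point of a given set, and they move it a bounded distance. Write $\|u\|_r$ for the norm of $u$ restricted to $\operatorname{diam}A\le r$. If $\zeta$ is a Lipschitz function of $\operatorname{diam}A/r$, equal to $1$ below $3/4$ and to $0$ above $7/8$, we obtain for large $r$
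$$
\|d(\zeta u)\|^2\le C\|u\|_r\|Hu\|_r+Cr^{-2}\|u\|_r^2. \tag{2.5}
$$

Next, let $v$ be supported on $m$-magnon sets of diameter at most $r$, with $m\ge2$. Then
$$
m\|v\|^2\le Cr^2\|dv\|^2, \tag{2.6}
$$
with $C$ independent of $m$. To see this, put $\Theta(A)=\sum_{x\in A}x^2-\frac1m(\sum_{x\in A}x)^2$ and $L_0=\sum_x\nabla_x$. We have $L_0\sum x^2=2m$, while $L_0(\sum x)^2$ is the number of allowed moves, which is at most $2m$. Thus $L_0\Theta\ge2m-2$. A move from a set in the support of $v$ changes $\Theta$ by at most $2r+1$. Summation by parts gives
$$
(2m-2)\|v\|^2\le\sum v^2L_0\Theta\le Cr\sqrt m\,\|v\|\,\|dv\|,
$$
which is (2.6).

### 2.2 Spectral weight of the current

**Proposition 2.** *For every $a<4$ there is $C_a$ such that, for all $\rho$ and $E>0$,*
$$
\big\|1_{[0,E]}(H)\,[j]\big\|^2\le C_a\,\chi\,E^a. \tag{2.7}
$$

Equivalently, $\langle[j],e^{-tH}[j]\rangle$ decays at least as $t^{-4+\varepsilon}$. For the hydrodynamic theory of such long-time tails see [20].

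The reflection commutes with $H$ and $[j]$ is odd. Sets of one or two points are translates of their mirror images, so odd vectors contain at least three magnons. The proposition follows from the next statement.

**Lemma 3.** *There is $C_0$ with the following property. For each $\vartheta\in(0,\frac14)$ there are $r_0$ and $C_\vartheta$ such that, for all $\rho\in[0,1]$, $r\ge r_0$ and odd $u$,*
$$
\|u\|_{\vartheta r}\le C_0\vartheta^4\|u\|_r+C_\vartheta r^2\|Hu\|_r. \tag{2.8}
$$

Indeed, choose $\vartheta$ with $2C_0\vartheta^4\le\vartheta^a$. Let $b(r)\le1$ be the supremum of $\|u\|_r$ over odd unit vectors in the range of $1_{[0,E]}(H)$. For such vectors $\|Hu\|_r\le Eb(r)$. So $b(\vartheta r)\le\vartheta^ab(r)$ for $r_0\le r\le\kappa E^{-1/2}$. Iteration gives $b(2R)\le CE^{a/2}$. The vector $[j]$ is supported on diameters at most $2R$ and $\|[j]\|^2\le C\chi$, so (2.7) follows.

### 2.3 Large $r$ limit

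We first treat the limiting problem. Let $m\ge3$, and let $U(z_1,\dots,z_m)$ be symmetric, odd, translation invariant and harmonic on $\{\operatorname{diam}z<\frac12\}$. Write $\|U\|_s$ for its $L^2$ norm on $\{\operatorname{diam}z<s\}$ modulo translations. Then
$$
\|U\|_\vartheta\le C_1\vartheta^4\|U\|_{1/2}, \tag{2.9}
$$
with $C_1$ independent of $m$.

The Taylor terms of degree $0$ and $2$ vanish because $U$ is odd. The term of degree $1$ vanishes by symmetry and translation invariance. Interior estimates therefore give the factor $C_m\vartheta^{3+(m-1)/2}$, which proves (2.9) for bounded $m$. For large $m$ we use $\int|\nabla(\zeta U)|^2=\int|\nabla\zeta|^2U^2$ and the continuum version of (2.6), which has the same proof. They give $\|U\|_{s/2}\le Cm^{-1/2}\|U\|_s\le2^{-4}\|U\|_s$, and we iterate.

Now suppose that Lemma 3 fails for $C_0=2C_1$ and some $\vartheta$. Then there is a sequence of triples $(r,\rho,u)$, whose index we suppress, with
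$$
r\to\infty,\quad\rho\to\rho_*,\quad\|u\|_r=1,\quad r^2\|Hu\|_r\to0,\quad\|u\|_{\vartheta r}\ge2C_1\vartheta^4. \tag{2.10}
$$

*Compactness.* By (2.5), $r\|d(\zeta u)\|\le C$. By (2.6), the part of $\zeta u$ with more than $m$ magnons has squared norm at most $C/m$.

For fixed $m$, parametrise the classes by their gaps in $\mathbb N^{m-1}$. A gap is increased by moving all magnons to its right one step, starting with the last. So $\|dv\|$ is equivalent to the usual lattice gradient norm in these coordinates. Rescale lengths by $r^{-1}$ and values by $r^{(m-1)/2}$. By Rellich's theorem, along a subsequence each component of $\zeta u$ converges in $L^2$ to some $U_m\in H^1$, and the difference quotients converge weakly. We extend $U_m$ symmetrically from the chamber $z_1<\dots<z_m$.

If every $U_m$ is harmonic on $\{\operatorname{diam}z<\frac12\}$, then (2.9) and the bound on high magnon numbers give $\limsup\|u\|_{\vartheta r}\le C_1\vartheta^4$. This contradicts (2.10). It remains to prove harmonicity.

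*The limiting flux.* We use oscillating test functions. Fix $m$, an index $i\le m$, and a smooth translation invariant function $\phi$ whose support is compact, modulo translations, in the open chamber intersected with $\{\operatorname{diam}z<\frac12\}$. For a finite combination $\omega$ of the $\psi_A$ put
$$
\omega^{i,\phi}=r^{-(m-1)/2}\sum_{z_1<\dots<z_m,\ z_i=0}\phi(z/r)\;\omega\,\psi_{\{z_q:\,q\ne i\}}.
$$
For large $r$ the added magnons are far from each other and from $\omega$. So $\|\omega^{i,\phi}\|\to\|\omega\|\,\|\phi\|_{L^2}$, and the operators $c$ and $\nabla_x$, for fixed $x$, act only on $\omega$. Along a subsequence
$$
r\langle du,\omega^{i,\phi}\rangle\to\langle\Xi,\omega\rangle\quad\text{for all }\omega,\qquad\Xi\in\ell^2.
$$

The vector $du$ satisfies
$$
\nabla_0\Xi=-2\Xi,\qquad\nabla_x\Xi=\nabla_0\tau_x\Xi\quad(|x|\ge2) \tag{2.11}
$$
in place of $\Xi$. Since $\|\tau_x(\omega^{i,\phi})-(\tau_x\omega)^{i,\phi}\|=O(1/r)$, these relations pass to the limit. By Appendix A, $\Xi\in\mathbb Re+\mathcal R$.

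Next take $v=[f^{i,\phi}]$ with $f=\psi_A$ and $A\neq\emptyset$. Then $\|v\|\le C$ and $\|dv-(d[f])^{i,\phi}\|=O(1/r)$. Indeed, the bonds near $A$ produce $d[f]$, and moving one of the added magnons only differentiates $\phi$. By (2.10), $r\langle Hu,v\rangle\to0$, so (2.2) gives $\langle\Xi,c\,d[f]\rangle=0$ at density $\rho_*$. Thus $\Xi$ is a multiple of $e_{\rho_*}$. This holds for every subsequential limit, and (2.3) yields
$$
r\big\langle du,(c-D(\rho_*))\,e^{i,\phi}\big\rangle\to0. \tag{2.12}
$$

*Harmonicity.* Let $\theta$ be smooth, translation invariant and compactly supported modulo translations in $\{\operatorname{diam}z<\frac12\}$. It need not vanish on the walls of the chamber. Put $v(z)=r^{-(m-1)/2}\theta(z/r)$ on ordered $m$-tuples. For any $\phi_1,\dots,\phi_m$ as above,
$$
\limsup\Big\|r\,dv-\sum_ie^{i,\phi_i}\Big\|\le C\sum_i\|\partial_i\theta-\phi_i\|_{L^2(\text{chamber})},
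$$
and the right side can be made arbitrarily small. So (2.12) allows us to replace $c$ by $D(\rho_*)$ in $r^2\langle du,c\,dv\rangle=2r^2\langle Hu,v\rangle\to0$. We obtain $\int\nabla U_m\cdot\nabla\theta=0$ over the chamber. Summing over the chambers shows that $U_m$ is harmonic. Lemma 3 and Proposition 2 are proved.

## 3 Decomposition of the current

We now construct the functions in the last column of Table 1. Since the local density in the steady state is random, they must not depend on $\rho$.

We write $\|\cdot\|_\rho$ for the Bernoulli $L^2$ norm. The notation $a\prec b$, or $a=O_\prec(b)$, means that $|a|\le C_\varepsilon\ell^\varepsilon b$ for every $\varepsilon>0$, uniformly in $\rho$. Let $X=\sum_xx\eta_x$, so that $\nabla_0X=\eta_0-\eta_1$.

**Proposition 4.** *For every large $\ell$ there are functions $F,h,V$ of the sites in $[-\ell,\ell]$ such that*
$$
j+LF=h-\tau h+V. \tag{3.1}
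$$
*Put $\xi=\nabla_0(X+\sum_x\tau_xF)$, $W=\frac12c\,\xi^2$ and $\xi^+=1+\sum_x|\nabla_0\tau_xF|$. Then $\mathbb E_\rho V=0$ for all $\rho$, and*
$$
\|F\|_\infty\le C\ell^2,\qquad\|h\|_\infty+\|V\|_\infty+\|\xi^+\|_\infty\le C\ell^3, \tag{3.2}
$$
$$
\|V\|_\rho\prec\ell^{-7/2},\qquad\|h\|_\rho+\|W\|_\rho\prec1,\qquad\|\xi^+\|_\rho^2\le C\ell, \tag{3.3}
$$
$$
|\mathbb E_\rho h-\Phi(\rho)|+|\mathbb E_\rho W-\sigma(\rho)|+\Big|\mathbb E_\rho\Big[V\Big(X+\sum_x\tau_xF\Big)\Big]\Big|\prec\ell^{-6}. \tag{3.4}
$$

Only finitely many terms contribute to the last expectation. By continuity it suffices to treat $0<\rho<1$. The proof occupies the next two subsections.

### 3.1 Resolvents in a box

Let $k=\lfloor\ell/20\rfloor$ and $T=k^2/\log^4k$. Let $L_k$ be the sum of the terms of $L$ that involve only sites in $[-k,k]$. With the Markov operator $\mathcal G=(1-TL_k)^{-1}$ we define
$$
F=T(\mathcal G+\mathcal G^2+\mathcal G^3)j,\qquad J=j+LF=\mathcal G^3j+(L-L_k)F.
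$$
Only boundedly many bonds contribute to $(L-L_k)F$. Hence $\|F\|_\infty+\|J\|_\infty\le C\ell^2$ and $\|\xi^+\|_\infty\le C\ell^3$.

Apply (2.4) to $-L_k$ with $\zeta_A=\exp(\kappa\max_{x\in A}|x|/\sqrt T)$. It gives $\langle\zeta^2f,-L_kf\rangle\ge-C\kappa^2T^{-1}\|\zeta f\|^2$, so $\|\zeta\mathcal Gf\|\le2\|\zeta f\|$ for small $\kappa$. The operator $L-L_k$ acts only on sets that come close to the ends of the box. Therefore $(L-L_k)\mathcal G^ij$ is *negligible* for $i\le3$, meaning that its norm is at most $\sqrt\chi$ times a quantity that decays faster than any power of $\ell$.

We have $\langle j,f\rangle^2\le C\chi\langle f,-L_kf\rangle$ for functions $f$ in the box. Inserting this in
$$
\|\mathcal Gj\|_\rho^2+T\langle\mathcal Gj,-L_k\mathcal Gj\rangle=\langle j,\mathcal Gj\rangle
$$
bounds both terms on the left by $C\chi/T$. Since $\mathcal G$ contracts the norm and the energy,
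$$
\|J\|_\rho\prec\sqrt\chi\,\ell^{-1},\qquad\sum_x\|\nabla_xF\|_\rho^2\le C. \tag{3.5}
$$
The second bound implies $\|\xi^+\|_\rho^2\le C\ell$.

Put $\mathsf G=(1+TH)^{-1}$. For $1\le i\le3$ we have $[\mathcal G^ij]=\mathsf G([\mathcal G^{i-1}j]+\text{negligible})$. Hence, with a negligible vector $w$,
$$
[F]=T(\mathsf G+\mathsf G^2+\mathsf G^3)[j]+\mathsf Gw,\qquad[J]=\mathsf G^3[j]-H\mathsf Gw.
$$
Integrating against the spectral measure bounded in (2.7), we find
$$
\|[J]\|^2\prec\chi\ell^{-8},\qquad\|H^{-1/2}[J]\|^2+|\langle[J],[F]\rangle|\prec\chi\ell^{-6}. \tag{3.6}
$$

For finite $v$ one has $\frac12\langle\xi,c\,dv\rangle=-\langle[J],v\rangle$. Moreover $\xi-\sqrt\chi\,e_\rho\in\mathcal R$ and $ce_\rho\perp\mathcal R$. So (3.6) gives
$$
\|\xi-\sqrt\chi\,e_\rho\|_\rho^2\prec\chi\ell^{-6},\qquad\mathbb E_\rho W-\sigma\prec\chi\ell^{-6}, \tag{3.7}
$$
and
$$
-\mathbb E_\rho[XJ]=\tfrac12\langle\nabla_0X,c\,\xi\rangle=\mathbb E_\rho W+\langle[J],[F]\rangle=\chi\big(D+O_\prec(\ell^{-6})\big). \tag{3.8}
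$$

Finally, compare the functions $\xi$ built at scales $\ell$ and $\ell/2$. Their difference is $O_\prec(\ell^{-3})$ in $L^2$ and $O(\ell^3)$ uniformly, hence $O_\prec(1)$ in $L^4$. Summing over dyadic scales gives $\|W\|_\rho\prec1$.

### 3.2 Averaging over permutations

The function $J$ depends on $[-2k,2k]$ and has mean zero at every density. Hence its average over the permutations of any interval containing its support vanishes.

For fixed $\rho$, translate each set in the magnon expansion of $J$ until its leftmost point is $0$. This gives
$$
J=(1-\tau)h_\rho+V_\rho,\qquad\|V_\rho\|_\rho=\|[J]\|\prec\ell^{-4}. \tag{3.9}
$$
Both $h_\rho$ and $V_\rho$ depend on $[-2k,4k]$, and the translates of $V_\rho$ are orthogonal at density $\rho$. We use these two functions only in estimates.

Let $S$ be the average over permutations of $[-10k,-1]$, let $S'=\tau S\tau^{-1}$, and put $U=\sum_{|x|\le5k}\tau_xJ$. Since $S'\tau_{-5k}J=0$, we have $\tau SU=S'U+\tau_{5k+1}J$. That is,
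$$
\tau_{5k+1}J=-(1-\tau)SU+(S-S')U. \tag{3.10}
$$
Inserting (3.9) and telescoping gives
$$
\big\|(S-S')U-(1-\tau)S\tau_{-5k}h_\rho\big\|_\rho\le2\Big\|\sum_{|x|\le5k}\tau_xV_\rho\Big\|_\rho\prec\ell^{-7/2}. \tag{3.11}
$$

We still have to identify the gradient in (3.11) without reference to $\rho$. Let $p$ be the number of particles in $[-10k,0]$ and $b=\eta_{-10k}-\eta_0$. The functions $(1-\tau)B$, with $B$ a symmetric function on $[-10k,-1]$, are exactly the functions $a(p)b$, where $a(p)=B(p)-B(p-1)$. For a function $f$ on $[-10k,0]$ with mean zero at every density define
$$
\Pi f=\frac{\mathbb E[Xf\mid p]}{\mathbb E[Xb\mid p]}\;b,
$$
with $X$ restricted to this interval and $\Pi f=0$ on the empty and the full configuration. It is the only function $a(p)b$ that has the same covariance with $X$ as $f$ at every density.

Exchanging the two end sites shows that $\mathbb E[Xb\mid p]=-5k\,\mathbb E[b^2\mid p]$. Also $\operatorname{Var}(X\mid p)\le Ck^3\,\mathbb E[b^2\mid p]$. Therefore
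$$
\mathbb E[(\Pi f)^2\mid p]\le Ck\,\mathbb E[f^2\mid p]. \tag{3.12}
$$
Every local function $f$ satisfies
$$
-\mathbb E_\rho[X(1-\tau)f]=\chi\,\partial_\rho\mathbb E_\rho f. \tag{3.13}
$$
By uniqueness, this implies $\Pi\tau_{-5k}(1-\tau)h_\rho=(1-\tau)S\tau_{-5k}h_\rho$.

Now define $B$ by $(1-\tau)B=\Pi\tau_{-5k}J$ and $B(0)=0$, and set
$$
\tau_{5k+1}h=B-SU,\qquad\tau_{5k+1}V=(S-S')U-\Pi\tau_{-5k}J.
$$
Then (3.1) is (3.10). The function $\tau_{5k+1}V$ differs from the one estimated in (3.11) by $\Pi\tau_{-5k}V_\rho$. So $\|V\|_\rho\prec\ell^{-7/2}$ by (3.12).

By construction $\chi\,\partial_\rho\mathbb E_\rho h=\chi\,\partial_\rho\mathbb E_\rho B=-\mathbb E_\rho[XJ]$. With (3.8) this gives $\mathbb E_\rho h-\Phi\prec\ell^{-6}$, and with (3.13) it gives $\mathbb E_\rho[XV]=0$. As $[V]=[J]$, the last term of (3.4) is bounded by (3.6).

Finally, (3.12), (3.5) and (B1) of Appendix B show that the increments of $B$ are $O_\prec(\ell^{-1/2})$. So $\|B\|_\infty\prec\ell^{1/2}$, and the mean and variance of $B$ are $O_\prec(1)$. Together with $\|U\|_\rho\prec1$ and $\|U\|_\infty\le C\ell^3$ this gives the remaining bounds of Proposition 4.

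## 4 The steady state

We return to the open chain. Section 4.1 introduces a corrected local equilibrium measure, as in [10]. In Section 4.2 we derive Fick's law with an error controlled by the entropy production relative to this measure. That quantity is bounded in Section 4.3, and Theorem 1 follows in Section 4.4.

### 4.1 Corrected local equilibrium

From now on
$$
\ell=\lfloor N^{2/15}\rfloor,\qquad\text{so that}\qquad N\asymp\ell^{15/2},\quad\sqrt N\,\ell^{-4}\asymp\ell^{-1/4}.
$$
Put $x_-=200\ell$, $x_+=N-200\ell$ and $n=x_+-x_-$. Let $y_x$ be $(x-x_-)/n$ truncated to $[0,1]$. For a function $G$ on $[0,1]$ write $G_x=G(y_x)$ and
$$
\varphi_G=\sum_xG_x(\eta_x-\bar\rho_x)+\sum_x(G_{x+1}-G_x)\tau_xF. \tag{4.1}
$$
If $G(0)=G(1)=0$, the reservoirs do not act on $\varphi_G$.

Let $\lambda=\log(\bar\rho/(1-\bar\rho))$, $\varphi=\varphi_\lambda$, and let $\nu$ be the probability measure proportional to $e^\varphi$. Both reservoirs satisfy detailed balance with respect to $\nu$. Let $\nu_0$ be the product measure with densities $\bar\rho_x$. For a measure $\pi$ put $g=\sqrt{\pi/\nu}$ and
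$$
\mathcal D_I=\sum_{x,x+1\in I}\sum_\eta(\nabla_x\sqrt\pi)^2,\qquad
\mathcal E=N\sum_{\eta\to\eta'}\nu(\eta)\big(g(\eta')-g(\eta)\big)^2,\qquad
\Gamma(f)=\mathbb E_\pi\sum_x(\nabla_xf)^2.
$$
The sum in $\mathcal E$ includes the reservoir transitions, and $\mathcal D$ stands for $\mathcal D_{[1,N]}$.

Let $I$ be an interval of length $O(\ell)$ and let $Z$ be a function of at most half of its sites. Write $\sqrt\pi$ as its average over permutations of $I$ plus a remainder. By (B2) the remainder has squared norm at most $C\ell^2\mathcal D_I$. Together with (B1) this gives, for $\pi$ of bounded mass,
$$
\mathbb E_\pi|Z|\le C\sup_\rho\mathbb E_\rho|Z|+C\|Z\|_\infty\ell^2\mathcal D_I, \tag{4.2}
$$
$$
|\mathbb E_\pi Z|\le C\sup_\rho\|Z\|_\rho\,\ell\,\mathcal D_I^{1/2}+C\|Z\|_\infty\ell^2\mathcal D_I\qquad\text{if }\mathbb E_\rho Z=0\text{ for all }\rho. \tag{4.3}
$$

Call $x$ interior if $x_-+5\ell<x<x_+-5\ell$. With constants proportional to $\|G\|_{C^3}$,
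$$
|\nabla_x\varphi_G|\le\frac CN\tau_x\xi^+,\qquad\Big|\nabla_x\varphi_G-\frac{G'(y_x)}n\tau_x\xi\Big|\le\frac{C\ell}{N^2}\tau_x\xi^+\quad(x\text{ interior}). \tag{4.4}
$$
Only $O(\ell)$ non-interior bonds have $\nabla_x\varphi_G\neq0$. So (4.2) and Proposition 4 give
$$
\Gamma(\varphi_G)\le C\|G\|_{C^3}^2\big(N^{-1}+\ell^{-6}\mathcal D\big). \tag{4.5}
$$

We next estimate distant exchanges. The exchange of $x$ and $z$ is a product of at most $2|x-z|$ neighbour exchanges. Each partial product shifts an interval by one site and alters boundedly many other sites. Summing by parts, it changes the first sum in $\varphi$ by $O(1)$ and the second by $O(\ell^3/N)$. The triangle inequality in $L^2(\nu)$ therefore gives, for a probability measure $\pi$ and $g_0=\sqrt{\pi/\nu_0}$,
$$
\mathbb E_{\nu_0}\big(g_0(\eta^{x,z})-g_0(\eta)\big)^2\le C\big(|x-z|\,\mathcal E/N+\ell^6N^{-2}\big). \tag{4.6}
$$
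A flip at $z$ is a flip at $1$ conjugated by an exchange. We sum (4.6) over $z$, use the logarithmic Sobolev inequality for the product measure $\nu_0$, and note that $|\log(\nu/\nu_0)|\le C\ell^2$. This yields
$$
\mathbb E_\pi\log(\pi/\nu)\le CN\mathcal E+C\ell^2. \tag{4.7}
$$

Bisect $(x_-,x_+]$ repeatedly into parts whose lengths differ by at most one. Fix a generation with lengths between $\ell^5$ and $3\ell^5$, and call its members blocks. Let $\rho_B$ be the particle density of an interval $B$, and let $\hat\rho(y)$ be the step function of the block densities. Define
$$
\tilde\rho=\hat\rho-\bar\rho,\qquad\Delta=\mathbb E_\pi\|\tilde\rho\|_{L^2}^2.
$$
Let $\mathsf s_q$ be the normalised sine modes on $[0,1]$, with $\mathsf s_q''=-\omega_q\mathsf s_q$, and let $P_K$ project onto the first $K$ of them. For every $\varepsilon>0$ there is $K$, independent of $N$ and $\pi$, such that
$$
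\mathbb E_\pi\|(1-P_K)\tilde\rho\|_{L^2}^2\le\varepsilon(\mathcal E+\Delta)+C\ell^{-5}. \tag{4.8}
$$

To prove this, take two blocks $B,B'$ in the same interval of generation $i$. Let $\lambda_B,\lambda_{B'}$ be the values of $\lambda$ at their first sites, and put
$$
Z=\rho_{B'}(1-\rho_B)-e^{\lambda_{B'}-\lambda_B}\rho_B(1-\rho_{B'}).
$$
In $\mathbb E_\pi[Z\eta_z(1-\eta_x)]$ exchange $x\in B$ and $z\in B'$, which changes $Z$ by $O(\ell^{-5})$. Using (4.6) and averaging over $x,z$, we get $\mathbb E_\pi Z^2\le C(b+\sqrt{b\,\mathbb E_\pi Z^2})$ with $b=2^{-i}\mathcal E+\ell^{-5}$. So $\mathbb E_\pi Z^2\le Cb$.

On the other hand $Z=\tilde\rho_{B'}-\tilde\rho_B+O(2^{-i}(|\tilde\rho_B|+|\tilde\rho_{B'}|))$, with $\tilde\rho$ evaluated at the first sites. Hence the mean square distance from $\tilde\rho$ to its projection on step functions of generation $i$ is at most $C2^{-i}(\mathcal E+\Delta)+C\ell^{-5}$. For fixed $i$, the norm of $1-P_K$ on these step functions tends to zero as $K\to\infty$, uniformly in $N$. This proves (4.8).

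### 4.2 Fick's law with an error term

In this subsection $\pi$ is a probability measure with $\mathcal D\le C/N$. We first replace local functions by block densities, using a dyadic argument in the spirit of [21].

**Lemma 5.** *Let $U$ depend on $[-5\ell,5\ell]$, with $\|U\|_\rho\prec1$ and $\|U\|_\infty\le C\ell^6$. Suppose that $\mathbb E_\rho U-f(\rho)\prec\ell^{-6}$ for a fixed $f\in C^2[0,1]$. Then for every Lipschitz function $w$,*
$$
\mathbb E_\pi\Big[\frac1n\sum_{x_-<x\le x_+}w_x\tau_xU-\int_0^1w\,f(\hat\rho)\Big]\prec\ell^{-4}. \tag{4.9}
$$

By (4.2), $\mathbb E_\pi|\tau_xU|\prec\ell^{1/2}$. So we may also omit $O(\ell)$ terms, or change the weights by $O(1/N)$.

*Proof.* For an interval $B$, let $U_B$ be the permutation average over $B$ of a copy of $U$ placed in $B$, and let $w_B=\sum_{x\in B}w_x$. Continue the bisection down to lengths between $25\ell$ and $60\ell$. By (4.3), replacing each $\tau_xU$ by $U_B$, where $B\ni x$ belongs to this last generation, costs $O_\prec(\ell^{3/2}/N+\ell^9/N^2)=O_\prec(\ell^{-6})$.

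At this scale $\|U_B\|_\infty\prec1$ by (B1). So by (B3), for lengths $25\ell\le k\le3\ell^5$,
$$
U_B=f(\rho_B)+O_\prec(\ell/k). \tag{4.10}
$$
Let $B$ have length $k$ and halves $B_1,B_2$, and put $Z=w_{B_1}U_{B_1}+w_{B_2}U_{B_2}-w_BU_B$. Its permutation average over $B$ vanishes. In (4.10) expand $f$ about $\rho_B$. The linear terms cancel up to $O(k^2N^{-1}|\rho_{B_1}-\rho_{B_2}|)$. Since $k^3\le CN^2$, this gives
$$
|Z|\prec\ell\,\big(1+k(\rho_{B_1}-\rho_{B_2})^2\big).
$$
By (B4) there is $b\prec\ell$ such that $\log\mathbb Ee^{sZ/b}\le Cs^2$ for $|s|\le\kappa$, under every uniform measure on $B$ with fixed particle number. The entropy inequality and (B2) then give
$$
\mathbb E_\pi Z\prec\ell\big(k\mathcal D_B^{1/2}+k^2\mathcal D_B\big).
$$
After summing over a generation and dividing by $n$, the cost is $O_\prec(\ell\sqrt k/N+\ell k^2/N^2)=O_\prec(\ell^{-4})$. There are $O(\log N)$ generations. Applying (4.10) to the blocks finishes the proof. ∎

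**Lemma 6.** *Uniformly for bounded $\|G\|_{C^3}$, and with $\mathrm{Err}=O_\prec(\ell^{-4}+\ell^{-2}\sqrt{\mathcal E}+\ell^{-3/2}\mathcal E)$,*
$$
n\,\mathbb E_\pi L\varphi_G=\mathbb E_\pi\int G''\big(\Phi(\hat\rho)-\Phi(\bar\rho)\big)-\int G'\,\Phi(\bar\rho)'+\mathrm{Err}, \tag{4.11}
$$
$$
\frac n2\,\mathbb E_\pi\sum_xc_x(\nabla_x\varphi_G)^2=\mathbb E_\pi\int G'^2\sigma(\hat\rho)+O_\prec(\ell^{-4}). \tag{4.12}
$$

*Proof.* By (4.2), $\mathbb E_\pi(\tau_x\xi^+)^2\le C\ell$. So (4.12) follows from (4.4) and Lemma 5 with $U=W$. For (4.11) we use (3.1):
$$
L\varphi_G=\sum_x(G_{x+1}-2G_x+G_{x-1})\tau_xh+\sum_x(G_{x+1}-G_x)\tau_xV.
$$

*The terms with $h$.* By Lemma 5, $n$ times the first sum has expectation
$$
\mathbb E_\pi\Big[\int G''\Phi(\hat\rho)+G'(0)\tau_{x_-}h-G'(1)\tau_{x_+}h\Big]+O_\prec(\ell^{-4}).
$$
On $I=[1,x_-+\ell]$, given the other sites, the conditional law of $\nu$ is the Bernoulli measure of density $\rho_a$ times a factor $1+O(\ell^3/N)$. Since $\mathbb E_\pi|\tau_{x_-}h|\prec1$, dividing $\pi$ by this factor costs $O_\prec(\ell^3/N)$.

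Under the Bernoulli measure on $I$, the variance is at most $C\ell^2$ times the Dirichlet form of the exchanges and the flip at site $1$. This follows by moving each single-site flip to site $1$. Arguing as for (4.3), we get
$$
\mathbb E_\pi\tau_{x_-}h-\Phi(\rho_a)\prec\ell\sqrt{\mathcal E/N}+\ell^5\mathcal E/N+\ell^{-4},
$$
which is of order $\mathrm{Err}$. The same holds at $x_+$ with $\rho_b$. An integration by parts produces the main terms of (4.11).

*The terms with $V$.* Let $I=x+[-3\ell,3\ell]$, let $S_I$ be the permutation average over $I$, and put $\varphi_I=(1-S_I)\varphi=O(\ell^3/N)$. Split
$$
\tau_xV=e^{-\varphi_I}\tau_xV+(1-e^{-\varphi_I})\tau_xV.
$$
The form $\mathcal D_I$ of the measure $\pi e^{-\varphi_I}$ is at most $C$ times the contribution of the bonds of $I$ to $\mathcal E/N$. So (4.3) and the Cauchy–Schwarz inequality give
$$
\sum_x\big|\mathbb E_\pi[e^{-\varphi_I}\tau_xV]\big|\prec\ell^{-5/2}\sqrt{\ell\mathcal E}+\ell^6\mathcal E/N,
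$$
again of order $\mathrm{Err}$.

For the second part put $\Lambda=(1-S_{[-3\ell,3\ell]})(X+\sum_z\tau_zF)$. It depends on $[-5\ell,5\ell]$ and $|\Lambda|\le C\ell^3$. For interior $x$,
$$
1-e^{-\varphi_I}=n^{-1}\lambda'(y_x)\tau_x\Lambda+O(\ell^6/N^2).
$$
By (4.2), $\mathbb E_\pi|\tau_xV|\prec\ell^{-5/2}$. Hence the last error term and the non-interior $x$ contribute $O_\prec(\ell^{-4})$ in total. What remains is an average of the form (4.9) with $U=V\Lambda$ and $w=G'\lambda'$. Here $\|U\|_\rho\prec1$, and $\mathbb E_\rho U\prec\ell^{-6}$ by (3.4). Lemma 5 with $f=0$ completes the proof. ∎

We also need these estimates with a weight. Let $\Psi$ be bounded and independent of $\eta_1,\eta_N$, with $\Gamma(\Psi)\le CN^{-2}$. For real $\Psi$ with $|\Psi|\le1$, the probability measure proportional to $(2+\Psi)\pi$ has $\mathcal D\le C/N$, and its $\mathcal E$ is at most $C(\mathcal E+1/N)$. By linearity, (4.9), (4.11) and (4.12) remain true with $\mathbb E_\pi[\Psi\,\cdot\,]$ in place of $\mathbb E_\pi$, the deterministic term being multiplied by $\mathbb E_\pi\Psi$.

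### 4.3 Entropy production

We now use stationarity. The estimate is a variant of Yau's inequality [22], with a quadratic Lyapunov function for the lowest modes. To control exponential moments later, we prove it for a tilted steady state.

Let $G(0)=G(1)=0$, $\|G\|_{C^3}\le M$ and $0<t\le n^{-1/2}$. Put
$$
\Psi_q=\frac{\varphi_{\mathsf s_q}}n,\qquad Q=A\,n\sum_{q\le K}\frac{\Psi_q^2}{2\omega_q},\qquad\Omega=Q+\varphi_G.
$$
With $p=1/(1-t)$ define
$$
\mathcal Z(G)=\big\|e^{t\Omega}\mu/\nu\big\|_{L^p(\nu)},\qquad\pi=\Big(\frac{e^{t\Omega}\mu}{\mathcal Z\nu}\Big)^p\nu,\qquad\text{so that}\qquad\mathcal Z\pi=\mu\,g^{2t}e^{t\Omega}. \tag{4.13}
$$

**Lemma 7.** *There are $A,K,\kappa>0$, depending only on $M$ and the rates, such that for large $N$ the measure (4.13) satisfies $\mathcal D\le C/N$ and*
$$
\kappa(\mathcal E+\Delta)\le\mathbb E_\pi\int\tilde\rho\,\mathcal AG+Ct\|G\|_{C^3}^2+O_\prec(\ell^{-4}). \tag{4.14}
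$$

*Proof.* For $z>0$, $|w|\le1$ and $t\le\frac12$, the bound $z^{2t}\le1+2t(z-1)$ implies
$$
z^{2t}e^w-1\le w+Cw^2+t(z^2-1)-\tfrac t2(z-1)^2.
$$
For a transition $\eta\to\eta'$ take $z=g(\eta')/g(\eta)$ and $w=t(\Omega(\eta')-\Omega(\eta))$. Sum against $\pi(\eta)$ times the rate. The left side vanishes by stationarity of $\mu$, applied to $g^{2t}e^{t\Omega}$. The reservoirs do not contribute to the term $z^2-1$, by detailed balance. Dividing by $t$, we get
$$
\kappa\,\mathcal E/N\le\mathbb E_\pi\sum_xc_x\big(e^{\nabla_x\varphi}-1\big)+\mathbb E_\pi L\Omega+Ct\,\Gamma(\Omega). \tag{4.15}
$$

For any $f$, summation by parts gives $|\mathbb E_\pi Lf|\le C\sqrt{\mathcal D\,\Gamma(f)}$. Also $\mathcal D\le C\mathcal E/N+C\Gamma(\varphi)$. So (4.15) implies $\mathcal D\le C(\Gamma(\varphi)+\Gamma(\Omega))$. The $\Psi_q$ are bounded, and (4.5) gives $\mathcal D\le C/N$. Section 4.2 now applies, including the weights $\Psi_q$ and $\Psi_q^2$.

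Multiply (4.15) by $n$. We have $\Phi(\bar\rho)'=\bar\sigma\lambda'$ and $\nabla_x\varphi=O(\ell^3/N)$. By Lemma 6 the first term on the right becomes
$$
\mathbb E_\pi\int\Big[\lambda''\big(\Phi(\hat\rho)-\Phi(\bar\rho)\big)+\lambda'^2\big(\sigma(\hat\rho)-\sigma(\bar\rho)\big)\Big]+\mathrm{Err}.
$$
The coefficient of $\tilde\rho$ in the integrand is $(\bar\sigma\lambda')'/\chi(\bar\rho)=0$. So this term is at most $C\Delta+\mathrm{Err}$. Similarly,
$$
n\,\mathbb E_\pi L\varphi_G\le\mathbb E_\pi\int\tilde\rho\,\mathcal AG+C\Delta+\mathrm{Err}.
$$
In both bounds the constant in front of $\Delta$ comes from Taylor's theorem and does not depend on $A$ or $K$.

Next, $\Psi_q=\int\mathsf s_q\tilde\rho+O(\ell^{-5/2})$. The weighted form of (4.11) gives
$$
n\,\mathbb E_\pi LQ=-A\,\mathbb E_\pi\int(P_K\tilde\rho)\big(\Phi(\hat\rho)-\Phi(\bar\rho)\big)+O(\ell^{-5/2}\sqrt\Delta)+\mathrm{Err}.
$$
Since $\min c\le\Phi'\le\max c$, the first term is at most $-\kappa A\Delta+CA\,\mathbb E_\pi\|(1-P_K)\tilde\rho\|_{L^2}^2$. Finally, (4.5) and the weighted form of (4.12) give
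$$
nt\,\Gamma(\Omega)\le Ct\|G\|_{C^3}^2+C_{A,K}\,t\Delta+O_\prec(\ell^{-4}).
$$

Choose $A$ so large that $\kappa A\Delta$ dominates the terms $C\Delta$. Then choose $K$ by (4.8), so that the high modes can be absorbed. For large $N$ the remaining terms containing $\mathcal E$ or $\Delta$ are absorbed at a cost $O_\prec(\ell^{-4})$. ∎

Take $G=0$ and let $t\to0$ at fixed $N$. Then $\pi\to\mu$, and the steady state itself satisfies
$$
\mathcal D\le C/N,\qquad\mathcal E+\Delta\prec\ell^{-4}. \tag{4.16}
$$
As a by-product, (4.11) with $G(y)=y$ shows that $N$ times the steady current equals $\Phi(\rho_a)-\Phi(\rho_b)+O(N^{-8/15+\varepsilon})$.

### 4.4 Fluctuations and correlation functions

Let $G\in C_c^\infty(0,1)$ and $G^s=e^{s\mathcal A}G$. The operator $\mathcal A$ is self-adjoint and strictly negative in $L^2(dy/D(\bar\rho))$, and $G$ lies in the domain of all its powers. Hence $\|G^s\|_{C^3}\le Ce^{-\kappa s}$, and both $G^s$ and $\mathcal AG^s$ vanish at $0$ and $1$.

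Put $\hat Y(G)=\varphi_G/\sqrt n$. It differs from $Y_N(G)$ by $O(\ell^2/\sqrt N)=o(1)$ uniformly, so it suffices to treat $\hat Y$. Lemma 5 with $U=\eta_0$ gives, for the measures and weights of Section 4.2,
$$
\mathbb E_\pi\big[\Psi\,\hat Y(\mathcal AG^s)\big]=\sqrt n\;\mathbb E_\pi\Big[\Psi\int\tilde\rho\,\mathcal AG^s\Big]+O_\prec(\ell^{-1/4}). \tag{4.17}
$$

*Convergence in law.* By (4.5), $\Psi=e^{i\hat Y(G^s)}$ is an admissible weight for $\mu$. Expanding $n^2\,\mathbb E_\mu L\Psi=0$ to second order gives
$$
i\sqrt n\;\mathbb E_\mu\big[\Psi\,nL\varphi_{G^s}\big]=\mathbb E_\mu\Big[\Psi\,\frac n2\sum_xc_x(\nabla_x\varphi_{G^s})^2\Big]+O(\ell^3N^{-3/2}).
$$
Apply Lemma 6. By (4.16), linearising $\Phi$ costs $O(\sqrt n\,\Delta)$, and replacing $\sigma(\hat\rho)$ by $\bar\sigma$ costs $O(\sqrt\Delta)$. These errors and $\sqrt n\,\mathrm{Err}$ are all $O_\prec(\ell^{-1/4})$. With (4.17) we arrive at
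$$
\frac d{ds}\mathbb E_\mu e^{i\hat Y(G^s)}=\Big(\int\bar\sigma\,(\partial_yG^s)^2\Big)\mathbb E_\mu e^{i\hat Y(G^s)}+O_\prec(\ell^{-1/4}).
$$
Integrate up to $s_N=C\log N$, where $\hat Y(G^{s_N})\to0$ uniformly. It follows that $\hat Y(G)$ converges in law to a centred Gaussian variable of variance
$$
2\int_0^\infty\!ds\int\bar\sigma\,(\partial_yG^s)^2=\int\chi(\bar\rho)G^2+\int_0^\infty\!ds\int\bar\sigma''\,(G^s)^2. \tag{4.18}
$$
The equality is obtained by differentiating $\int\chi(\bar\rho)(G^s)^2$ in $s$ and integrating by parts. This variance is twice the right side of (1.3).

*Exponential moments.* Take $t=n^{-1/2}$ in (4.13), so that $t\Omega=tQ+\hat Y(G)$. Since $Q\ge0$, Hölder's inequality gives $\mathbb E_\mu e^{\hat Y(G)}\le\mathcal Z(G)$. Let $\pi$ be the measure (4.13) for $G^s$. By (4.17) and (4.14),
$$
\frac d{ds}\log\mathcal Z(G^s)=\mathbb E_\pi\hat Y(\mathcal AG^s)\ge-Ce^{-\kappa s}-O_\prec(\ell^{-1/4}).
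$$
Integrating up to $s_N$ gives $\log\mathcal Z(G)\le\log\mathcal Z(0)+C$.

For $G=0$, (4.14) says that $\mathcal E+\Delta\prec\ell^{-4}$. By (4.13), $\mathcal Z^{-1}=\mathbb E_\pi[g^{-2t}e^{-tQ}]$. Jensen's inequality and (4.7) then give
$$
\log\mathcal Z(0)\le t\,\mathbb E_\pi\big[\log(\pi/\nu)+Q\big]\prec\ell^{-1/4}.
$$
So $\mathbb E_\mu e^{\hat Y(G)}$ is bounded in $N$ for every $G$. Applied to $2G$, this gives uniform integrability, and (1.3) follows.

*The kernel.* Self-adjointness gives $p_s(w,y)\le Cp_s(y,w)$. So $|\mathcal C|$ is at most a multiple of the Green function $\int_0^\infty p_s\,ds$, which is bounded. Moreover
$$
2\iint\mathcal C(y,y')\,\mathcal AG(y)\,G(y')=-\int\bar\sigma''G^2.
$$
Suppose that $\mathcal C=0$ and $\rho_a\ne\rho_b$. Then $\bar\sigma$ is affine, so $\sigma$ is an affine function of $\Phi$ between $\rho_a$ and $\rho_b$. By analyticity the same holds on $[0,1]$. This is impossible, because $\Phi$ is strictly increasing while $\sigma$ vanishes at $0$ and $1$ and is positive in between. The proof of Theorem 1 is complete.

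## 5 Conclusions

We have shown that the Gaussian fluctuations and long-range correlations known from the exact solution of the open SSEP persist for every rate of the form (1.1), arbitrarily far from equilibrium. Their limit depends on the bulk dynamics only through $D$, and on the reservoirs only through $\rho_a$ and $\rho_b$. The part played by triangularity in [5] is taken over by the spectral estimate (2.7).

The proof uses one space dimension, reflection symmetry, and reversibility of the bulk dynamics with respect to the Bernoulli measures. Without reflection symmetry the current can couple to even modes, which would have to be subtracted before Section 3 applies. Interacting Gibbs measures would require a substitute for the magnon basis.

The exact formulas of [5] also contain finer information. For the SSEP the connected $k$-point function is of order $N^{1-k}$. For general rates and $k\ge3$, Theorem 1 shows only that its smooth averages are $o(N^{-k/2})$. Proving the SSEP scaling in general, and pointwise convergence of the two-point function, remain open problems.

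## A Closed forms

We show that a vector $\Xi\in\ell^2$ satisfying (2.11) lies in $\mathbb Re+\mathcal R$. This is the one-dimensional case of Varadhan's classification of closed forms [8–10], and the magnon basis gives a short proof.

The conditions preserve the magnon number $m$. For $m=0$ they give $\Xi=0$, and for $m=1$ they give $\Xi\in\mathbb Re$. Let $m\ge2$, and regard $(\tau_x\Xi)(A)$ as an increment along the edge from $A$ to $A^{x,x+1}$. By (2.11) it is antisymmetric and sums to zero around every square formed by two disjoint moves.

These squares generate all cycles. Indeed, at a vertex of a cycle where $\sum_{x\in A}x$ is maximal, either the cycle backtracks, or we can replace the vertex by the coordinatewise minimum of its two neighbours. The procedure terminates, because no vertex falls below the coordinatewise minimum of the original cycle.

Thus $\tau_x\Xi=\nabla_xv$ for all $x$, with a function $v$ on $m$-point sets, and $v(A+1)-v(A)$ is constant. The constant is a sum of $m$ values of $\Xi$ on sets of arbitrarily large diameter, so it vanishes. Hence $v$ is a function of the gaps in $\mathbb N^{m-1}$ with square summable gradient.

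Let $\bar v_r$ be the mean of $v$ on the shell $[1,2r]^{m-1}\setminus[1,r]^{m-1}$. Let $\zeta_r$ be a cutoff that falls from $1$ to $0$ inside this shell with slope $O(1/r)$. By the Poincaré inequality on the shell, $d(\zeta_r(v-\bar v_r))\to dv=\Xi$. So $\Xi\in\mathcal R$.

## B Standard inequalities

Let $u_{k,p}$ be the uniform measure on configurations of $p$ particles on an interval of $k$ sites. All constants below are independent of $k$ and $p$.

**(B1)** On any $k'\le k/2$ sites, $u_{k,p}$ is at most $C$ times the Bernoulli measure of density $\rho=p/k$. For $p=0,k$ the two measures agree. Otherwise their ratio is a point probability of $\mathrm{Bin}(k-k',\rho)$ divided by the probability that $\mathrm{Bin}(k,\rho)=p$. By Stirling's formula the former is at most $C(k\chi)^{-1/2}$ and the latter is at least $\kappa(k\chi)^{-1/2}$.

**(B2)** The logarithmic Sobolev inequality for simple exclusion [23] states that $\operatorname{Ent}(f^2)\le Ck^2\sum_x\mathbb E(\nabla_xf)^2$ under $u_{k,p}$. It implies the same bound for $\operatorname{Var}f$.

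**(B3)** On any $k'$ sites, the total variation distance between $u_{k,p}$ and the Bernoulli measure of density $p/k$ is at most $4k'/k$ [24].

**(B4)** If $B_1,B_2$ are the two halves of the interval, Hoeffding's inequality for sampling without replacement [25] gives $\mathbb E\exp(\kappa k(\rho_{B_1}-\rho_{B_2})^2)\le C$ under $u_{k,p}$.

## References

[1] H. Spohn, "Long range correlations for stochastic lattice gases in a non-equilibrium steady state," *J. Phys. A* **16** (1983) 4275.

[2] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim, "Macroscopic fluctuation theory," *Rev. Mod. Phys.* **87** (2015) 593.

[3] B. Derrida, J. L. Lebowitz and E. R. Speer, "Large deviation of the density profile in the steady state of the open symmetric simple exclusion process," *J. Stat. Phys.* **107** (2002) 599.

[4] C. Landim, A. Milanés and S. Olla, "Stationary and nonequilibrium fluctuations in boundary driven exclusion processes," *Markov Process. Related Fields* **14** (2008) 165.

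[5] R. Frassek, "Eigenstates of triangularisable open XXX spin chains and closed-form solutions for the steady state of the open SSEP," *J. Stat. Mech.* (2020) 053104.

[6] R. Frassek and C. Giardinà, "Exact solution of an integrable non-equilibrium particle system," arXiv:2107.01720.

[7] F. Casini, R. Frassek and C. Giardinà, "The boundary-driven multispecies harmonic process," arXiv:2607.26262.

[8] S. R. S. Varadhan, "Nonlinear diffusion limit for a system with nearest neighbor interactions II," *Pitman Res. Notes Math.* **283** (1993) 75.

[9] J. Quastel, "Diffusion of color in the simple exclusion process," *Comm. Pure Appl. Math.* **45** (1992) 623.

[10] T. Funaki, K. Uchiyama and H.-T. Yau, "Hydrodynamic limit for lattice gas reversible under Bernoulli measures," *IMA Vol. Math. Appl.* **77** (1996) 1.

[11] G. Eyink, J. L. Lebowitz and H. Spohn, "Hydrodynamics of stationary non-equilibrium states for some stochastic lattice gas models," *Commun. Math. Phys.* **132** (1990) 253.

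[12] C. Kipnis, C. Landim and S. Olla, "Macroscopic properties of a stationary non-equilibrium distribution for a non-gradient interacting particle system," *Ann. Inst. H. Poincaré Probab. Statist.* **31** (1995) 191.

[13] T. Funaki, "Equilibrium fluctuations for lattice gas," in *Itô's Stochastic Calculus and Probability Theory*, Springer, 1996.

[14] C.-C. Chang and H.-T. Yau, "Fluctuations of one dimensional Ginzburg-Landau models in nonequilibrium," *Commun. Math. Phys.* **145** (1992) 209.

[15] M. Jara and O. Menezes, "Non-equilibrium fluctuations of interacting particle systems," arXiv:1810.09526.

[16] P. Gonçalves, M. Jara, R. Marinho and O. Menezes, "CLT for NESS of a reaction-diffusion model," *Probab. Theory Related Fields* **190** (2024).

[17] T. Funaki, C. Gu and H. Wang, "Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process," arXiv:2404.12234.

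[18] M. Avellaneda and F.-H. Lin, "Compactness methods in the theory of homogenization," *Comm. Pure Appl. Math.* **40** (1987) 803.

[19] C. Bernardin, "Regularity of the diffusion coefficient for lattice gas reversible under Bernoulli measures," *Stochastic Process. Appl.* **101** (2002) 43.

[20] A. A. Michailidis, D. A. Abanin and L. V. Delacrétaz, "Corrections to diffusion in interacting quantum systems," *Phys. Rev. X* **14** (2024) 031020.

[21] P. Gonçalves and M. Jara, "Nonlinear fluctuations of weakly asymmetric interacting particle systems," *Arch. Ration. Mech. Anal.* **212** (2014) 597.

[22] H.-T. Yau, "Relative entropy and hydrodynamics of Ginzburg-Landau models," *Lett. Math. Phys.* **22** (1991) 63.

[23] T.-Y. Lee and H.-T. Yau, "Logarithmic Sobolev inequality for some models of random walks," *Ann. Probab.* **26** (1998) 1855; H.-T. Yau, "Logarithmic Sobolev inequality for generalized simple exclusion processes," *Probab. Theory Related Fields* **109** (1997) 507.

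[24] P. Diaconis and D. Freedman, "Finite exchangeable sequences," *Ann. Probab.* **8** (1980) 745.

[25] W. Hoeffding, "Probability inequalities for sums of bounded random variables," *J. Amer. Statist. Assoc.* **58** (1963) 13.
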